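\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\hh}{\mathfrak h}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\OO}{\mathcal O}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\CM}{\mathsf{CM}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\pr}{par}
\DeclareMathOperator{\diag}{diag}
\numberwithin{equation}{section}

\begin{document}
\title{Tame Cohen-Macaulay singularities in dimension three}
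\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A central problem in Cohen-Macaulay representation theory is to find the singularities whose indecomposable Cohen-Macaulay modules depend on at most one parameter.

We solve this problem for non-Gorenstein isolated singularities of dimension three over the complex numbers. The tame ones form two infinite series, of multiplicities three and four, together with the cones over the two smooth quartic surface scrolls and the quotient singularity $\frac13(1,1,2)$. Each of them is a family of punctured projective lines over a plane. We obtain all of its Cohen-Macaulay modules, by a truncation, from the matrix factorizations of the discriminant curve.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}

The complexity of the category $\CM R$ of maximal Cohen-Macaulay (CM) modules over a CM local ring $R$ is measured by its representation type \cite{LW,Y}. The ring is called \emph{tame} if the indecomposable CM modules of each rank depend on at most one parameter. We count rings of finite type as tame.

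In dimension one, Drozd and Greuel \cite{DG} proved that a reduced curve singularity of infinite type is tame precisely when it birationally dominates a plane curve of type $T_{pq}$. In dimension two, the tame rings include the simple elliptic singularities \cite{Ka}, the cusps \cite{DGK} and the degenerate cusps \cite{BD}. Kn\"orrer periodicity \cite{Kn} produces tame hypersurfaces in all higher dimensions.

Much less is known about non-Gorenstein rings of dimension three. Auslander and Reiten \cite{AR} found two of finite type, the cones over the cubic scroll and over the Veronese surface. Faenzi and Malaspina \cite{FM} showed that the \emph{graded} CM modules over the two smooth quartic surface scrolls are tame, and Faenzi and Pons-Llopis \cite{FP} determined the graded representation type of arithmetically CM varieties which are not cones. These two results concern graded modules over standard graded rings, and they leave open the local problem.

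\begin{problem}\label{problem}
Which non-Gorenstein CM isolated singularities of dimension three are tame?
\end{problem}

We answer Problem \ref{problem} in characteristic zero. The answer is governed by a plane curve.

\begin{theorem}[Theorems \ref{reduction} and \ref{classification}]
A complete non-Gorenstein CM isolated singularity of dimension three over $\mathbb C$ is tame if and only if it is one of the families of punctured projective lines over $\mathbb C[[x,y]]$ defined below, with discriminant of type ADE or $T_{pq}$. In particular, its multiplicity is then at most five.
\end{theorem}

Our construction of CM modules resembles one of Buchweitz, Iyama and Yamaura \cite{BIY}. For a graded Gorenstein ring of dimension one, they describe the modules over the graded total quotient ring by a matrix algebra, and return to CM modules by the truncation $(-)_{\ge0}$. For the union of $m$ coordinate axes, the corresponding matrix algebra is $k^m$ and the truncations are the modules $\bigoplus_pV_p[z_p]$. We show that a tame threefold is a deformation of such a curve, and construct its CM modules over the base of the deformation. Truncation corresponds to the operation of taking polar parts. The algebra $k^m$ corresponds to an order in an $m\times m$ matrix algebra, whose lattices are the matrix factorizations of the discriminant.

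\subsection{Our results}

Let $k$ be an uncountable algebraically closed field of characteristic zero. We consider the following conditions on $R=k[[T_1,\dots,T_e]]/I$.
\begin{itemize}
\item[(R1)] $R$ is a CM isolated singularity of dimension three.
\item[(R2)] $R$ is not Gorenstein.
\end{itemize}
A \emph{one-parameter family} is a finitely generated module over $C[[T_1,\dots,T_e]]/(I)$, where $C$ is a finitely generated $k$-algebra of dimension at most one. We call $R$ \emph{tame} if, for each $n$, there is a one-parameter family whose closed fibres include all indecomposable CM modules of rank $n$.

Let $A=k[[x,y]]$, with maximal ideal $\nn$ and fraction field $K$. For vectors $v,v'$ with two entries, put $[vv']=\det(v,v')$. A \emph{datum} $(c,\nu)$ of size $m\ge3$ consists of pairwise non-proportional $c_1,\dots,c_m\in K^2$ and of $\nu_1,\dots,\nu_m\in K^\times$ satisfying the following conditions, where we write $p$ for $c_p$ inside brackets.
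\begin{itemize}
\item[(D1)] $\varphi_p^{qr}:=\nu_p[qr]/([qp][rp])$ belongs to $\nn$ for all distinct $p,q,r$.
\item[(D2)] $\Delta_{pq}:=-\nu_p\nu_q/[pq]^2=\varphi_p^{qr}\varphi_q^{pr}$ is squarefree for all $p\ne q$.
\end{itemize}
Its \emph{discriminant} $\Delta$ is the least common multiple of the $\Delta_{pq}$. In homogeneous coordinates $w=(w_0,w_1)$ on $\PP^1_K$, consider the rational functions
\[z_{qp}=\frac{\nu_q[wp]}{[wq][pq]}\qquad(p\ne q).\]
Let $R(c,\nu)$ be the completion of $B:=A[z_{qp}\mid p\ne q]$ at the ideal generated by $\nn$ and all $z_{qp}$. We call $\Delta$ \emph{tame} if $A/(\Delta)$ is a reduced curve singularity of type ADE or $T_{pq}$.

\begin{theorem}\label{reduction}
For any datum of size $m$, the ring $R=R(c,\nu)$ has the following properties.
\begin{enumerate}[\rm(a)]
\item It satisfies (R1) and (R2), and has multiplicity $m$.
\item There is an essentially surjective additive functor from the category of matrix factorizations of $\Delta$ to $\CM R$. It sends factorizations of size $n$ to modules of rank $n$.
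\item If $\Delta$ is tame, then so is $R$.
\end{enumerate}
\end{theorem}

The analogue of (b) for $m=2$ is Kn\"orrer's functor for the hypersurface $z_{12}z_{21}=\Delta$. A related generalization to cyclic quotient surface singularities is due to Kalck and Karmazyn \cite{KK}.

Our second result says that every tame ring comes from a datum.

\begin{theorem}\label{structure}
If $R$ is tame and satisfies (R1) and (R2), then $R\simeq R(c,\nu)$ for a datum with the following property.
\begin{itemize}
\item[\rm(D3)] Among any three indices there are two, $p$ and $q$, with $\Delta_{pq}\notin\nn^3$.
\end{itemize}
\end{theorem}

After a change of the coordinates $w$, we may always assume
\begin{equation}\label{normal}
c_1=(1,0),\qquad c_2=(0,1),\qquad c_3=(-1,-1).
\end{equation}
With this normalization, the classification reads as follows.

\begin{theorem}\label{classification}
For a ring $R$ satisfying (R1) and (R2), the following are equivalent.
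\begin{enumerate}[\rm(a)]
\item $R$ is tame.
\item $R\simeq R(c,\nu)$ for a datum with tame discriminant.
\item $R$ is isomorphic to one of the following rings.
\begin{enumerate}[\rm(I)]
\item $R(c,\nu)$ with $m=3$ and $\nu=(f_1,f_2,f_3)$, where $f_i\in\nn$ and $f_1f_2f_3$ is tame.
\item $R(c,\nu)$ with $m=4$, $c_4=(f_2,f_1)$ and
\[\nu=(f_1,\ f_2,\ (f_1-f_2)g,\ f_1f_2(f_1-f_2)),\]
where $f_i\in\nn$, $g\in A$ and $f_1f_2(f_1-f_2)g$ is tame.
\item The completed cone over the scroll of type $(2,2)$ or $(1,3)$.
\item The quotient singularity $\frac13(1,1,2)$.
\end{enumerate}
\end{enumerate}
\end{theorem}

For the rings outside this list, we prove that their indecomposable CM modules need more than one parameter. We do not address wildness in the sense of representation embeddings.

\medskip\noindent
{\bf Conventions }
The maximal ideal of $R$ is $\mm$. For $f,g\in K$, we write $f\sim g$ if $f/g$ is a unit of $A$. The \emph{linear part} of an element of $\nn$ is its class in $\nn/\nn^2$. A bar denotes reduction modulo $\nn$.

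\section{Examples}

The following proposition gives familiar descriptions of some of the rings $R(c,\nu)$. It is proved in Section \ref{proof examples}.

\begin{proposition}\label{examples}
Let $(c,\nu)$ be a datum with $c_p\in A^2$ such that $[pq]$ is a unit whenever $p<q\le4$, and let $R=R(c,\nu)$.
\begin{enumerate}[\rm(a)]
\item If $m=3$, \eqref{normal} holds and $\nu=(x,y,g)$, then
\[R\simeq k[[x,y,z,u,v]]\Big/I_2\begin{pmatrix}x&y&z\\u&v&g(x,y)\end{pmatrix}.\]
In particular, a linear change of variables in $g$ does not change $R$.
\item If $m=4$ and the $\nu_p$ have order one and generate $\nn$, then $R$ is of type (III). Both rings of type (III) arise from such data with $\Delta$ a product of four distinct lines.
\item If $m=5$, $c_5=(x,y)$, $\nu_p=[5p]$ for $p\le4$ and $\nu_5=\nu_1\nu_2\nu_3\nu_4$, then $R$ is of type (IV), and $\Delta$ has four smooth branches with distinct tangents.
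\end{enumerate}
\end{proposition}

We shall use the following facts from the classification of plane curve singularities \cite[Chapter 16]{AGV}.
\begin{itemize}
\item[(T1)] A union of three distinct smooth branches is tame unless any two of them have contact of order at least three.
\item[(T2)] A reduced curve of multiplicity four is tame if its initial form has no triple factor.
\end{itemize}
For instance, the ring in (a) is tame for $g=x^2+y^{n+1}$ and every $n\ge1$. Part (b) and Theorem \ref{reduction} extend the tameness result of \cite{FM} from graded modules to all CM modules.

\section{Realizing Cohen-Macaulay modules as polar parts}\label{polar}

In this section, we fix a datum, put $R=R(c,\nu)$ and prove Theorem \ref{reduction}.

We have $z_{pq}z_{qp}=\Delta_{pq}$ and $z_{pr}-z_{pq}=\varphi_p^{qr}$. For each $p$, let $z_p$ be one of the functions $z_{pq}$. Then $z_{pq}=z_p-a_{pq}$ for all $q\neq p$, with $a_{pq}\in\nn$, and
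\begin{equation}\label{rim}
(z_p-a_{pq})(z_q-a_{qp})=\Delta_{pq}.
\end{equation}
The only pole of $z_p$ is $c_p$. Hence $1$ and the $z_p^j$ with $j\ge1$ form an $A$-basis of $B$, and $B/\nn B=k[z_1,\dots,z_m]/(z_pz_q\mid p\ne q)$.

Homogenizing \eqref{rim} gives a flat family of curves $\mathcal C\subset\PP^m_A$ whose closed fibre $\mathcal C_0$ consists of $m$ concurrent lines. The complement of $\Spec B$ consists of $m$ disjoint sections in the smooth locus, which we also denote by $c_p$.

Let $f$ be a prime factor of $\Delta$. By (D2), it divides at most one of $\varphi_p^{qr}$, $\varphi_q^{pr}$ and $\varphi_r^{pq}$. Therefore the indices split into two non-empty \emph{sides}, such that $f\mid\Delta_{pq}$ precisely when $p$ and $q$ are on different sides.

\begin{proof}[Proof of Theorem \ref{reduction}(a)]
The ring $R$ is CM of dimension three, being flat over $A$ with a CM curve as closed fibre. This fibre is smooth away from the origin. For a prime $f\in A$, the ring $B\otimes_AA_{(f)}$ is a localization of $A_{(f)}[z_1]$ if $f\nmid\Delta$, and of $A_{(f)}[z,z']/(zz'-\Delta_{pq})$ if $f\mid\Delta_{pq}$. It is regular by (D2), so (R1) holds.

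The embedding dimension of $R$ is $m+2$. The maximal ideal of $R/(\nn,\sum_pz_p)$ has square zero and dimension $m-1\ge2$. This gives (R2) and the multiplicity.
\end{proof}

Put $\theta_{qp}=\nu_q/[pq]$ for $p\ne q$, and $\theta_{pp}=1$. We have $\theta_{pq}\theta_{qp}=\Delta_{pq}$ and $\theta_{rq}\theta_{qp}=-\varphi_q^{pr}\theta_{rp}$ for distinct indices. Thus
\[\Lambda=(A\theta_{qp})_{1\le q,p\le m}\subset{\rm M}_m(K)\]
is an $A$-order. A \emph{$\Lambda$-lattice} of rank $n$ is a tuple $V=(V_p)$ of free $A$-submodules of rank $n$ in $K^n$ with $\theta_{qp}V_p\subset V_q$. We attach to it the module of polar parts
\[M^\circ=\bigoplus_{p=1}^mA[z_p]\,V_p/[wp].\]
Choose bases of the $V_p$, regard $\theta_{qp}$ as a matrix, and let $e_p$ be the row of basis vectors of $V_p/[wp]$. Then
\begin{equation}\label{relation}
(z_q-a_{qp})e_p=e_q\theta_{qp}\qquad(p\ne q).
\end{equation}
By induction on the order of the poles, $M^\circ$ is a $B$-module with generators $e_p$ and defining relations \eqref{relation}. It is free over $A$, and $\sum_pz_p$ is injective on $M^\circ/\nn M^\circ$ since it raises the order of the poles. Thus
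\[M(V):=R\otimes_BM^\circ\]
is a CM module of rank $n$. We have $M(V)/\nn M(V)=\bigoplus_p\overline V_p[[z_p]]$. By flatness over $A$, each element of $M(V)$ has a unique expansion $\sum_{p,j}z_p^je_pv_{pj}$ with $v_{pj}\in A^n$.

\begin{proposition}\label{dense}
Every $M\in\CM R$ is isomorphic to $M(V)$ for a $\Lambda$-lattice $V$.
\end{proposition}

\begin{proof}
Let $n$ be the rank of $M$. The radical of $\prod_pk[[z_p]]$ is contained in $R/\nn R$. Hence $M/\nn M$ is the preimage in $\bigoplus_pk[[z_p]]^n$ of a subspace $H\subset\bigoplus_pk^n$. Choose a complement $H'$ of $H$ spanned by standard basis vectors.

On the $p$-th line of $\mathcal C_0$, let $\mathcal E_p$ be the bundle of rank $n$ with a summand $\OO$ for each basis vector lying in $H'$, and a summand $\OO(-1)$ for each other one. Let $\FF_0$ be the kernel of the evaluation $\bigoplus_p\mathcal E_p\to(\bigoplus_pk^n)/H$ at the origin. Then $H^0(\FF_0)=H^1(\FF_0)=0$, and the completed stalk of $\FF_0$ at the origin is $M/\nn M$.

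The sheaf $\FF_0$ is trivial away from the origin, and $M/\nn^iM$ is free on the punctured formal neighbourhood of the origin. Lift the trivialization successively in $i$, and glue $M/\nn^iM$ to the trivial bundle. Grothendieck's existence theorem gives an $A$-flat sheaf $\FF$ on $\mathcal C$ with closed fibre $\FF_0$ and completed stalk $M$.

The sheaf $\FF$ has no cohomology. Hence its generic fibre is $\OO(-1)^n$, and its sections over $\Spec B$ correspond bijectively to their polar parts along the $c_p$. Write $H^0(\FF(c_p))=V_p/[wp]$, so that $V_p$ is free of rank $n$. Since $z_{qp}$ maps $\FF(c_p)$ to $\FF(c_q)$, the tuple $V$ is a $\Lambda$-lattice, and $\Gamma(\Spec B,\FF)=M^\circ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}(b)(c)]
(b) Reflexive $A$-modules are free, so a $\Lambda$-lattice is given by its localizations at the primes $f\in A$. Put $V'_p=\theta_{1p}V_p\subset V_1$. At a prime $f\nmid\Delta$, the lattice condition says that $V'_p=V_1$. At a prime $f\mid\Delta$, it says that $V'_p=V_1$ on the side of $1$, and that the $V'_p$ on the other side are equal to one module between $fV_1$ and $V_1$.

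Therefore $V\mapsto(V':=\bigcap_pV'_p\subset V_1)$ is an equivalence from $\Lambda$-lattices to inclusions of free modules with $\Delta V_1\subset V'\subset V_1$. These are the matrix factorizations of $\Delta$. Now apply Proposition \ref{dense}.

(c) If $M(V)$ is indecomposable of rank $n$, then $N=V_1/V'$ is zero or an indecomposable CM module over $A/(\Delta)$ with $n$ generators. By \cite{DG}, these modules lie in finitely many one-parameter families.

We recover $V'_p$, for $p\neq1$, as the kernel of $\Delta/\Delta_{1p}\colon V_1\to N$, and then $M(V)$ as the cokernel given by \eqref{relation}. Both steps make sense for families over a smooth curve. They commute with specialization outside finitely many points, since the torsion over the base of each module involved is finitely generated. This gives the required families of $R$-modules.
\end{proof}

\section{Proof of our results}

\subsection{Preliminaries}

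We count parameters by means of derivations of $k$. The relation between fields of definition and representation type also appears in \cite{BR}.

Fix a presentation of a ring $R$ satisfying (R1). Let $k_0\subset k$ be a countable subfield containing the coefficients of the equations of $R$ and of all other data fixed so far. If $R$ is tame, these include the families in the definition of tameness. Elements of $k$ are \emph{very general} if they are algebraically independent over $k_0$.

Let $\DD$ be the $k$-vector space of $k_0$-linear derivations of $k$. Their values on very general elements can be prescribed arbitrarily. Each $\partial\in\DD$ acts on $R$ through the coefficients of power series.

A \emph{$\partial$-connection} on a module $M$ is an additive map $\nabla\colon M\to M$ with $\nabla(ru)=r\nabla u+(\partial r)u$. Applying $\partial$ to the matrices of a free resolution gives a class $\kappa_M(\partial)\in\Ext^1_R(M,M)$, which vanishes precisely when a connection exists. Let $\DD_M$ be the kernel of $\kappa_M$, and let $\pr M$ be its codimension in $\DD$.

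\begin{lemma}\label{count}
Assume that $R$ is tame, and let $M\in\CM R$. Then $\pr M\le\operatorname{rank}M$. If $M$ is indecomposable or has rank two, then $\pr M\le1$.
\end{lemma}

\begin{proof}
An indecomposable module has a presentation over a field of transcendence degree at most one over $k_0$, so $\pr M\le1$. Moreover $\DD_{M\oplus M'}=\DD_M\cap\DD_{M'}$. If $M$ has rank one, then $\Ext^1_R(M,M)=H^1(\Spec R\setminus\{\mm\},\OO)=0$, so $\pr M=0$. The assertions follow.
\end{proof}

We also recall the following facts from \cite{A,L,E,Wu}. Let $\pi\colon Y\to\Spec S$ be the minimal resolution of a complete rational surface singularity, with exceptional curves $E_j\simeq\PP^1$, fundamental cycle $Z$ and canonical bundle $\omega=\OO(K_Y)$.
\begin{itemize}
\item[(S1)] We have $\mm_S\OO_Y=\OO(-Z)$, and $S$ has multiplicity $-Z^2$. Every non-zero effective exceptional cycle $C$ satisfies $\chi(\OO_C)\ge1$, with equality for $C=Z$.
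\item[(S2)] A line bundle is determined by its degrees on the $E_j$, which are arbitrary. Nef line bundles, such as $\omega$, are globally generated and have no $H^1$. A contraction of some of the $E_j$ has rational singularities.
\item[(S3)] A globally generated bundle $\NN$ with $H^1(\NN^*\otimes\omega)=0$ is called \emph{full}. In this case $N=H^0(\NN)$ is CM, and $\NN$ is $\pi^*N$ modulo torsion.
\item[(S4)] For each $j$, there is a globally generated bundle $\mathcal M_j$ with $H^1(\mathcal M_j^*)=0$ which has degree one on $E_j$ and degree zero on the other curves.
\end{itemize}
Since $H^1(\OO(-E_j))=0$, the map $H^0(\NN)\to H^0(\NN|_{E_j})$ is surjective for every globally generated bundle $\NN$.

\subsection{Hyperplane sections of tame rings}

In this subsection, $R$ is tame and satisfies (R1) and (R2). Let $x$ be a linear combination of the $T_j$ with very general coefficients, and let $S=R/(x)$. By Bertini's theorem, $S$ is a normal surface singularity.

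The next argument is a local analogue of Mumford's argument on zero-cycles \cite{Mu}.

\begin{proposition}\label{rational}
$S$ is a rational singularity.
\end{proposition}

\begin{proof}
Take a resolution $\widetilde X\to\Spec R$, which is an isomorphism away from $\mm$, with $\mm\OO_{\widetilde X}=\OO(-X)$. It suffices to show that each $\Theta\in\omega_R$ is a section of $\omega_{\widetilde X}(-X)$. Indeed, the residues of the forms $\Theta/x$ generate $\omega_S$, and they are then regular on the strict transform of $\Spec S$, which is smooth.

Assume that $\Theta$ has order $b$ along an exceptional prime divisor whose coefficient in $X$ is $n>b$. Let $O=k[[t,u_1,u_2]]$ be the completed local ring at a general point of this divisor, where $t$ is its equation. For a $k[[u_1,u_2]]$-module $L$ of finite length, put $Q=L[[t]]$. This is a CM $R$-module of dimension one. Thus a minimal free resolution gives an exact sequence
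\[0\to M\to F_1\to F_0\to Q\to0\]
with $M\in\CM R$. The rank of $M$ is at most a constant multiple of the length of $L$.

We claim that $\DD_M\subset\DD_L$. Let $\partial\in\DD_M$. The class $\kappa_Q(\partial)$ is induced by $\kappa_L(\partial)$. It is represented by the commutators of the differentials of $M\to F_1\to F_0$ with connections on its terms. Hence it factors through $(F_1\to F_0)[1]$ in the derived category. Consequently, for each $\delta\in\Ext^1_R(Q,Q)$, the product $\delta\kappa_Q(\partial)$ lies in the image of $\Ext^2_R(Q,R)\otimes_RQ$.

Let $\delta_0\in\Ext^1_{k[[u]]}(L,L)$. It defines an action of $O$ on $Q\oplus Q$ by triangular matrices. Since $R\subset k+t^nO$, we can divide the off-diagonal entries of the action of $R$ by $t^n$. This gives $\delta\in\Ext^1_R(Q,Q)$ with $t^n\delta=\delta_0$.

After inverting $t$, the Ext groups from $Q$ over $R$ and over $O$ agree. Grothendieck duality gives $\Ext^2_R(Q,\omega_R)=\Ext^2_O(Q,\omega_O)$. Multiplying by $\Theta$, we see that $\Ext^2_R(Q,R)$ maps into $t^{-b}\Ext^2_O(Q,O)$. Therefore
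\[t^{-n}\delta_0\kappa_L(\partial)\in t^{-b}\Ext^2_O(Q,Q)=t^{-b}\Ext^2_{k[[u]]}(L,L)[[t]].\]
As $n>b$, we get $\delta_0\kappa_L(\partial)=0$ for all $\delta_0$. Serre duality gives $\kappa_L(\partial)=0$, proving the claim.

Now take $L=k[[u]]^{2a}/(H+(u)^3k[[u]]^{2a})$, where $H$ is a very general subspace of dimension $3a$ in the part of degree two. The tangent space of the Grassmannian at $H$ has dimension $9a^2$. The kernel of its map to $\Ext^1(L,L)$ comes from linear changes of the generators, so it has dimension at most $4a^2$. Thus $\pr M\ge5a^2$, which contradicts Lemma \ref{count} for large $a$.
\end{proof}

We use the notation of (S1)--(S4) for $S$. Since $S$ is not Gorenstein, $m:=-Z^2\ge3$, and $K_Y$ has positive degree on some curve.

\begin{lemma}\label{order ideal}
Let $E$ be an exceptional curve with $Z\cdot E<0$, and put $\mm^+=H^0(\OO(-Z-E))\subset\mm_S$. Let $\NN$ be full, and let $\sigma\in N=H^0(\NN)$ satisfy $\sigma|_E\ne0$. Assume that $J=\{\phi(\sigma)\mid\phi\in\Hom_S(N,S)\}$ is contained in $\mm_S$.
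\begin{enumerate}[\rm(a)]
\item We have $J\not\subset\mm^+$.
\item If $\NN|_E$ is trivial, then $\dim_k\mm_S/(J+\mm^+)\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Bertini's theorem, the image of $E$ in the projectivized tangent cone of $R$ is the section by $x$ of an irreducible component $X_0$, taken with its reduced structure. Let $\pp\subset\mm$ consist of the elements whose classes in $\mm/\mm^2$ vanish on $X_0$. Then $\pp$ is stable under $\DD$. A general hyperplane section of $X_0$ spans a hyperplane in the span of $X_0$, so the preimage of $\mm^+$ in $R$ is $\pp+(x)$. Note that $\dim_k\mm_S/\mm^+\ge2$.

Take an exact sequence of $R$-modules $0\to M\xrightarrow{\alpha}F\xrightarrow{\epsilon}N\to0$, where $F$ is free with a basis $f_1,f_2,\dots$ such that $\epsilon(f_1)=\sigma$. Then $M\in\CM R$, and there is $\beta\colon F\to M$ with $\alpha\beta=x$ and $\beta\alpha=x$.

Decompose $M=\bigoplus_iM_i$ into indecomposables, with components $\alpha_i,\beta_i$, and put $v_i=\alpha_i\beta_if_1$. Then $\sum_iv_i=xf_1$ and $\epsilon(v_i)=0$. For any $\gamma\colon M_i\to F$, the map $\gamma\beta_i$ induces a map $N\to F/xF$. Hence $\gamma\beta_if_1\in JF$ modulo $x$, and in particular this holds for $v_i$. If $\nabla$ is a $\partial$-connection on $M_i$, we can also take $\gamma=\partial\circ\alpha_i-\alpha_i\circ\nabla$. This gives
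\begin{equation}\label{derivative}
\epsilon(\partial v_i)\in JN\qquad\text{for all }\partial\in\DD_{M_i}.
\end{equation}

(a) Assume $J\subset\mm^+$. Then $v_i\equiv xb_i$ modulo $\pp F$, for constant vectors $b_i$ with sum $f_1$. Choose $i$ with $\epsilon(b_i)|_E\ne0$. For $\partial\in\DD_{M_i}$, \eqref{derivative} gives $(\partial x)\epsilon(b_i)\in\mm^+N$, and hence $\partial x\in\mm^+$. For $\partial\in\DD$, the element $\partial x$ is an arbitrary linear combination of the $T_j$. So $\pr M_i\ge2$, a contradiction.

(b) Choose $\ell\colon\NN|_E\to\OO_E$ with $\ell(\sigma)=1$, and choose the basis so that $\ell\epsilon(f_j)=0$ for $j>1$. For $v\in\mm F$, regard $\epsilon(v)$ as a section of $\NN(-Z)$. Then $\ell\epsilon(v)$ is the class of the first coordinate of $v$ in $\mm_S/\mm^+$.

Thus the first coordinate of $v_i$ is congruent to $b_ix$ modulo $\pp$, for scalars $b_i$ with sum $1$. Choose $i$ with $b_i\ne0$. Then \eqref{derivative} gives $\partial x\in J+\mm^+$ for all $\partial\in\DD_{M_i}$. The assertion follows from $\pr M_i\le1$.
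\end{proof}

\begin{proposition}\label{two curves}
At most two curves satisfy $Z\cdot E_j<0$, and they have coefficient one in $Z$.
\end{proposition}

\begin{proof}
We may assume that $Z$ is not a single curve. Let $Z\cdot E_j<0$. The inequality $\chi(\OO_{Z-E_j})\ge1$ gives $-Z\cdot E_j\le K_Y\cdot E_j+1$.

The bundle $\NN=\mathcal M_j\otimes\omega$ is full. It is ample on some curve, so $N$ has no free summand, and every map $N\to S$ induces a map $\NN\to\OO(-Z)$. The restriction $\NN|_{E_j}$ has a line summand of degree $K_Y\cdot E_j+1$. By Lemma \ref{order ideal}(a), some $\phi\colon\NN\to\OO(-Z)$ is non-zero on this summand. Hence $(K_Y+Z)\cdot E_j=-1$, and $\phi$ is surjective along $E_j$.

Suppose that $Z\cdot E_l=0$ and that $\phi$ is surjective at a point of $E_l$. Since $\NN|_{E_l}$ is a sum of copies of $\omega|_{E_l}$, we get $K_Y\cdot E_l=0$, and $\phi$ is surjective along $E_l$. Letting $j$ vary and using connectedness, we see that all curves with $Z\cdot E_l=0$ satisfy $K_Y\cdot E_l=0$.

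Now $(K_Y+Z)\cdot Z=-2$ shows that the coefficients in $Z$ of the curves with $Z\cdot E_j<0$ add up to two. It remains to exclude the case of a single such curve $E$, with coefficient two. In this case
\[-Z\cdot E=m/2,\qquad K_Y\cdot E=m/2-1\ge1,\qquad(Z-2E)\cdot E=m/2+2\ge4.\]
Let $\rho\colon Y\to Y'$ contract all other curves. It embeds $E$, as $\mm_S\to H^0(\OO_E(-Z))$ is surjective. So the fundamental cycle of each singular point of $Y'$ has degree one on $E$.

We first find a contracted effective cycle $W$ such that $-W$ is $\rho$-nef, $\fd:=W\cap E$ has length two, and $H^0(\OO_W)=\OO_\fd$. If $Y'$ has two singular points, take the sum of their fundamental cycles. Otherwise, let $\mathcal I$ be the ideal of the subscheme of length two of $E$ at the unique singular point. Let $W$ be the minimum of the contracted parts $W_g$ of the divisors of the local functions $g\in\mathcal I$. If $g$ vanishes on $E$, then
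\[W_g\cdot E_l\le-E\cdot E_l=\tfrac12(Z-2E)\cdot E_l\]
for all contracted $E_l$. Thus $W_g\ge\frac12(Z-2E)$ and $W_g\cdot E\ge2$. It follows that $W\cdot E=2$ and $\rho_*\OO(-W)=\mathcal I$. Since $R^1\rho_*\OO(-W)=0$, the cycle $W$ has the required properties.

Let $\mathcal H$ be the line bundle of degree two on $E$ and degree zero on the other curves. Then $\LL=\mathcal H(-W)$ is nef, trivial on $E$ and not trivial. Since $\OO_W(W)\simeq\omega_W$ and $H^1(\omega_W)\simeq\OO_\fd$, we have exact sequences
\[H^1(\mathcal H^{-1}\otimes\mathcal B)\to H^1(\LL^{-1}\otimes\mathcal B)\to\mathcal B|_\fd\to0,\]
which are natural in line bundles $\mathcal B$ pulled back from $Y'$.

Choose $\psi_1,\dots,\psi_r\in H^1(\LL^{-1})$ with images $1,0,\dots,0$ in $\OO_\fd$, with $r$ minimal such that $\sum_iH^0(\omega)\psi_i=H^1(\LL^{-1}\otimes\omega)$. This is possible because the maps $H^0(\omega)\to\omega|_\fd$ and $H^0(\omega)\otimes H^1(\mathcal H^{-1})\to H^1(\mathcal H^{-1}\otimes\omega)$ are surjective. The corresponding extension
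\[0\to\OO^r\xrightarrow{(\sigma_1,\dots,\sigma_r)}\NN\to\LL\to0\]
is full, and it is trivial on $E$.

Any $\phi\colon\NN\to\OO$ satisfies $\sum_i\phi(\sigma_i)\psi_i=0$. By the choice of the $\psi_i$, all $\phi(\sigma_i)$ lie in $\mm_S$. Hence $\phi$ vanishes on a curve on which $\LL$ has positive degree. So $\phi(N)\subset\mm_S$, and $\phi$ factors through $\OO(-Z)$. The relation then holds in $H^1(\LL^{-1}(-Z))$. It shows that $\phi(\sigma_1)$, as a section of $\OO(-Z)$, vanishes on $\fd$. Since $\mm_S/\mm^+\to\OO(-Z)|_\fd$ is surjective, this contradicts Lemma \ref{order ideal}(b).
\end{proof}

\subsection{Proof of Theorem \ref{structure}}

Let $y$ be a second very general linear combination of the $T_j$. Then $R$ is flat over $A=k[[x,y]]$. By Proposition \ref{two curves}, the strict transform $\Gamma\subset Y$ of $\{y=0\}$ consists of $m$ smooth germs, each meeting $Z$ with multiplicity one. The map $\mm_S\to H^0(\OO_\Gamma(-Z))$ is surjective since $H^1(\OO_Y)=0$. Therefore
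\[R/\nn R=k[[z_1,\dots,z_m]]/(z_pz_q\mid p\ne q).\]

Deformations of this curve have equations of the form \eqref{rim}, by Rim \cite{Ri}; see also \cite{JS}. We recall the argument. Lift the $z_p$ to $R$, and expand elements of $R$ over $A$ in terms of $1$ and the $z_r^j$. Assume that $z_pz_q\in A+Az_p+Az_q$ modulo $\nn^i$ for all $p\ne q$.

Let $z_q\psi_{pq}(z_q)$ be the part of degree at least two in $z_q$ of the expansion of $z_pz_q$. Replacing each $z_p$ by $z_p-\sum_q\psi_{pq}(z_q)$ removes these parts modulo $\nn^{i+1}$. Then compare the coefficients of $z_r^j$ with $j\ge2$ in $(z_pz_q)z_r=z_p(z_qz_r)$. This shows that no $z_r$ with $r\ne p,q$ occurs in $z_pz_q$ modulo $\nn^{i+1}$. In the limit we obtain \eqref{rim}, with $a_{pq}\in\nn$ and $\Delta_{pq}\in A$.

Since $R$ is a domain, $\Delta_{pq}\ne0$. Thus the $z_p$ are rational functions of degree one on $\PP^1_K$, with distinct poles $c_p$ and with $z_p(c_q)=a_{pq}$. Define $\nu_p$ by
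\[z_p(w)-z_p(w')=\nu_p[ww']/([wp][w'p]).\]
Then $z_{pq}=z_p-a_{pq}$ and $\varphi_p^{qr}=a_{pq}-a_{pr}$. So (D1) holds, and $R$ is the completion of $B$.

Next we prove (D2). Let $f$ be a prime factor of $\Delta_{pq}$, and let $C$ be the fibre of $\Spec B$ over the residue field of $A_{(f)}$. It is connected, as one sees from the family $\mathcal C$, whose construction does not use (D2). The non-smooth locus of $\mathcal C$ is finite over $A$ and meets $\mathcal C_0$ only at the origin. Hence a singular point of $C$ is a prime $\qq$ of $R$, and $f\in\qq^2R_\qq$ because $R_\qq$ is regular.

By symmetry, assume that the partial derivative $f_x$ is not divisible by $f$. Take $\partial_j\in\DD$ with $\partial_jx=T_j$ and $\partial_jy=0$. Then $\partial_jf\in\qq$, and $\partial_jf\in f_xT_j+A$ by the chain rule. These equations express all $T_j$ in terms of $A_{(f)}$. Therefore $\qq$ is unique, and the $\partial_jf$ generate $\qq R_\qq$. The latter means that the quadratic part of $f$ at $\qq$ is non-degenerate.

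Thus $C$ has at most one singular point, and it is a node. Since $z_{pq}z_{qp}=0$ on $C$, there are two components, on which $z_{pq}$ and $z_{qp}$ respectively have a single simple pole. So $z_{pq}$ and $z_{qp}$ are regular parameters at the node. Hence $\Delta_{pq}\notin\qq^3R_\qq$, and $f^2\nmid\Delta_{pq}$.

Finally, assume $\Delta_{pq}\in\nn^3$. Then the product of the linear forms $z_{pq}$ and $z_{qp}$ vanishes on the tangent cone of $S$. So the directions of the $p$-th and $q$-th axes lie on different irreducible components of this cone. There are at most two components by Proposition \ref{two curves}, and (D3) follows. \qed

\subsection{Families of lattices}

In this subsection, we fix a datum satisfying (D3). We present $R=R(c,\nu)$ as a quotient of $A[[z_1,\dots,z_m]]$, and choose $k_0$ to contain the coefficients of the datum.

We say that a $\Lambda$-lattice $V$ is \emph{minimal from} $p$ if $\theta_{qp}V_p\subset\nn V_q$ for all $q\ne p$. It is \emph{minimal into} $q$ if the same inclusion holds for all $p\ne q$. The next lemma shows which parameters of $V$ survive in $M(V)$. It is in the spirit of the use of extension classes in $\mm\Ext^1$ in \cite{AR}.

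\begin{lemma}\label{invariance}
For $\partial\in\DD_{M(V)}$, there are square matrices $\alpha_1,\dots,\alpha_m$ over $A$ with the following property. Let $V$ be minimal from $p$, and let $q\ne p$. Let $U\subset V_q$ be a submodule containing $a_{qp}V_q$ and all $\theta_{qr}V_r$ with $r\ne q$. Then the columns of
\[\partial\theta_{qp}-\theta_{qp}\alpha_p+\alpha_q\theta_{qp}\]
belong to $\nn U$.
\end{lemma}

\begin{proof}
Let $\nabla$ be a connection on $M=M(V)$. Let $\pi_q\colon M\to V_q$ take the coefficient of $z_q^0e_q$, and put $\alpha_q=\pi_q(\nabla e_q)$. By \eqref{relation}, we have
\begin{equation}\label{nabla}
(z_r-a_{rp})\nabla e_p=(\nabla e_r)\theta_{rp}+e_r\partial\theta_{rp}\qquad(r\ne p).
\end{equation}
Modulo $\nn$, this says that $z_r\nabla e_p=0$ for all $r\ne p$. Hence $\nabla e_p-e_p\alpha_p$ is a sum of terms $z_p^je_pv$ with $j\ge1$ and of terms in $\nn M$.

For $r\ne q$, \eqref{relation} gives $\pi_q((z_q-a_{qp})z_r^je_r)=a_{rq}^j\theta_{qr}$. Thus $\pi_q((z_q-a_{qp})M)\subset U$, and the terms just mentioned contribute elements of $\nn U$. Applying $\pi_q$ to \eqref{nabla} with $r=q$ gives the assertion.
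\end{proof}

Call a triple $(p,q,r)$ of distinct indices \emph{admissible} if $\Delta_{pq}\notin\nn^3$. Number an admissible triple as $(1,2,3)$, impose \eqref{normal}, and scale each $c_p$ so that its entries are coprime elements of $A$. Then $\nu_3=-\varphi_3^{12}$, and $\nu_1,\nu_2$ have order one.

We call $p$ \emph{regular} if $\overline c_p\ne0$. The regular indices fall into \emph{clusters} according to the point $\overline c_p\in\PP^1(k)$. For an irregular index $s$, let $\hh_s$ be the ideal generated by the entries of $c_s$. If $p,q$ lie in different clusters, then $[pq]$ is a unit, and $[ps],[qs]$ are coprime generators of $\hh_s$.

\begin{lemma}\label{divisibility}
Let $q$ be regular.
\begin{enumerate}[\rm(a)]
\item We have $\nu_p/[pq]\in\nn$ for all $p\ne q$. In particular, $\nu_p\in\nn^2$ if $p$ lies in a cluster with more than one element.
\item If $s$ is irregular, then $[qs]$ divides $\nu_q$. In particular, $[qs]\sim\nu_q$ if $\nu_q$ has order one.
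\end{enumerate}
\end{lemma}

\begin{proof}
Choose $i\in\{1,2,3\}$ outside the cluster of $q$, and different from $p$ in (a). Apply (D1) to $\varphi_p^{iq}$ for (a), and to $\varphi_q^{is}$ for (b).
\end{proof}

Choose coordinates of $A$ with $x=\nu_1$ and $y$ general. Then $y$ divides no $\nu_p$, and its linear part is independent of every non-zero linear part of a $\nu_p$.

For regular $p$, choose $L_p\in{\rm M}_n(k)$ depending only on the cluster of $p$, with $L_1=0$ and very general entries otherwise. Given matrices $\Psi_p$ over $A$ with non-zero determinant, let $V_p\subset K^{2n}$ be the column span of $\left(\begin{smallmatrix}1&0\\yL_p&\nu_p\Psi_p^{-1}\end{smallmatrix}\right)$. In these bases,
\begin{equation}\label{theta}
\theta_{qp}=\frac1{[pq]}\begin{pmatrix}\nu_q&0\\y\Psi_q(L_p-L_q)&\nu_p\Psi_q\Psi_p^{-1}\end{pmatrix}.
\end{equation}

Suppose that all $\Psi_p$ are equal to one matrix $\Psi$. Then \eqref{theta} has entries in $\nn$ by Lemma \ref{divisibility}(a). For irregular $s$, put $V_s=\bigcap_q\theta_{qs}^{-1}V_q$, where $q$ runs over the regular indices. This module is reflexive, hence free, and $V$ is a $\Lambda$-lattice. We denote it by $V^0$ if $\Psi=1$, and by $V^y$ if $\Psi=\diag(1_{n/2},y1_{n/2})$. Note that $0\oplus\nu_sA^n\subset V^0_s$.

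\begin{lemma}\label{irregular}
Let $s$ be irregular and $\hh=\hh_s$. Let $V=V^0$, or let $V=V^y$ and $y\notin\hh$. Then every $(\xi,\zeta)\in V_s$ satisfies
\[y\xi\in\nn\hh A^n\quad\text{and}\quad d_q:=\Psi(\zeta-yL_q\xi)/[sq]\in\nn\Psi A^n+\hh A^n\]
for all regular $q$. Consequently, $V^0$ is minimal from and into every regular index.
\end{lemma}

\begin{proof}
The coordinates of $\theta_{qs}(\xi,\zeta)\in V_q$ are $(\nu_q\xi/[sq],d_q)$, so $d_q\in A^n$. Take three indices from different clusters, one of which is $q$, and call them $1,2,3$ in this computation. Subtract $L_1$ from all three matrices. Rescale the $h_i=[si]$ by units, and the $d_i$ accordingly, so that $h_1+h_2+h_3=0$. Then
\[y\Psi L_2\xi=h_1d_1-h_2d_2,\qquad y\Psi L_3\xi=h_1(d_1+d_3)+h_2d_3.\]
The matrix $L_2$ is invertible, and for even $n$ so is the matrix formed by the upper halves of $L_2$ and $L_3$. In both cases we get $y\xi=h_1\xi_1+h_2\xi_2$ with $\xi_i\in A^n$. Since $h_1,h_2$ is a regular sequence, we have, modulo $\hh$,
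\[d_1\equiv\Psi L_2\xi_1,\quad d_2\equiv-\Psi L_2\xi_2,\quad d_1+d_3\equiv\Psi L_3\xi_1,\quad d_3\equiv\Psi L_3\xi_2.\]
The diagonal entries of $\Psi$ are not in $\hh$, so $(L_3-L_2)\overline\xi_1=L_3\overline\xi_2$.

Moreover $\xi$ has no pole along $y$, so $h_1\xi_1+h_2\xi_2$ vanishes modulo $y$. Its leading coefficient in $x$ gives $\gamma_1\overline\xi_1+\gamma_2\overline\xi_2=0$, where $(\gamma_1,\gamma_2)\in k^2$ is non-zero and independent of the $L_i$. As the $L_i$ are very general, $\overline\xi_1=\overline\xi_2=0$. This proves the two inclusions.

They imply $\xi\in\nn A^n$ and $d_q\in\nn A^n$. So $V^0$ is minimal into regular indices, by Lemma \ref{divisibility}(b).

For the other direction, put $\langle(\xi,\zeta),(\xi',\zeta')\rangle=\xi\cdot\zeta'-\zeta\cdot\xi'$ and
\[V_p^\dagger=\{v\in K^{2n}\mid\langle v,V_p\rangle\subset\nu_pA\}.\]
Then $V^\dagger$ is a $\Lambda$-lattice. In dual bases, its matrix $\theta_{qp}$ is minus the transpose of the matrix $\theta_{pq}$ of $V$. At regular indices, $(V^0)^\dagger$ is the lattice $V^0$ formed with the transposed matrices $L_p$. So the computation above applies to $(V^0)^\dagger$, and $V^0$ is minimal from regular indices.
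\end{proof}

\begin{proposition}\label{obstruction}
Put $\fa=(\nu_1)+\nn^2$. The ring $R$ is not tame in any of the following cases.
\begin{enumerate}[\rm(a)]
\item There are at least five clusters. Or there are four, and the linear parts of the $\nu_p$ with $p$ regular either include zero or are all proportional.
\item The cluster of $3$ contains an index $t\ne3$.
\item Only $1,2,3$ are regular, $(\nu_1,\nu_2)=\nn$, $\nu_3\in\nn^3$, and some prime $f$ divides $\Delta_{3p}$ for all $p\ne3$.
\item Only $1,2,3$ are regular, and either $\nu_2,\nu_3\in(\nu_1)+\nn^3$, or $\nu_2\in\fa$ and $\nu_3\in\nn\fa$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each case we apply Lemma \ref{invariance} with $q=1$ to a lattice given by \eqref{theta}. Write $\alpha_p=(\alpha_p^{ij})$ in blocks. The coefficient of $x$ in the upper left block gives $\overline\alpha_p^{11}=\overline\alpha_1^{11}$. The lower left block then reads
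\begin{equation}\label{main}
\partial(y\Psi_1L_p)\equiv y\Psi_1L_p\alpha_1^{11}-\alpha_1^{22}y\Psi_1L_p+\nu_p\Psi_1\Psi_p^{-1}\alpha_p^{21}-x\alpha_1^{21}.
\end{equation}
In (a)--(c) we take $U=\nn V_1$, so this is a congruence modulo $\nn^2$.

(a) Take $V=V^0$ with $n=1$, after replacing $y$ by $y+ux$ with $u$ very general. Put $\tau=\overline\alpha_1^{11}-\overline\alpha_1^{22}$. Then \eqref{main} becomes
\[y\,\partial L_p+xL_p\,\partial u\equiv\tau yL_p+\overline\alpha_p^{21}\nu_p-\overline\alpha_1^{21}x.\]
If there are $l$ clusters, the vector $(\partial u,\partial L_p)$ takes all values in $k^l$ as $\partial$ runs over $\DD$. For $\partial\in\DD_{M(V)}$, the congruence expresses it as a linear function of $\partial u$, $\tau$ and $\overline\alpha_1^{21}$.

If some $\nu_p\in\nn^2$, then $\overline\alpha_1^{21}=-L_p\partial u$. If all linear parts are multiples of $x$, then $\partial L_p=\tau L_p$. So two variables suffice in these situations. In every case $\pr M(V)\ge2$. Since $M(V)$ has rank two, Lemma \ref{count} shows that $R$ is not tame.

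In the remaining cases, we construct for arbitrarily large even $n$ a lattice $V$ such that each $\partial\in\DD_{M(V)}$ satisfies
\begin{equation}\label{flag}
\partial L_p=L_pP-QL_p\qquad(p=2,3)
\end{equation}
for some $P,Q\in{\rm M}_n(k)$, where $Q$ preserves $0\oplus k^{n/2}$. Then
\[\pr M(V)\ge2n^2-n^2-\tfrac34n^2=\tfrac14n^2,\]
while $M(V)$ has rank $2n$. So Lemma \ref{count} applies again.

(b)(c) In case (b), let $f$ be a prime factor of $\nu_t/[3t]$. Then $f\nmid\nu_3$, since $\Delta_{1t}$ and $\Delta_{3t}$ are squarefree. In case (c), put $t=3$; here $f\mid\nu_3$.

Let $p$ be regular with $f\mid\nu_p$. By (D2), it lies in the cluster of $3$, so $\nu_p\in\nn^2$. We claim that $f\nmid[ps]$ for irregular $s$. Assume otherwise. In case (b), $\nu_s$ is then divisible by $f\nu_1\nu_2[3s]$. So $\Delta_{13},\Delta_{1s},\Delta_{3s}\in\nn^3$, contrary to (D3). In case (c), $f$ divides $\nu_3$ and $\nu_s$ exactly once, as $\Delta_{13}$ and $\Delta_{1s}$ are squarefree. So $f\nmid\Delta_{3s}$, again a contradiction.

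Let $o$ be the order of $f$. The normalization of $A/(f)$ has a minimal presentation by an $o\times o$ matrix $\psi$ with determinant $f$. The entries of $\psi$ lie in $\nn$, and those of $f\psi^{-1}$ lie in $\nn^{o-1}$. Let $n$ be a multiple of $2o$. Put $\Psi_p=\diag(1_{n/2},\psi,\dots,\psi)$ if $f\mid\nu_p$, and $\Psi_p=1$ otherwise. For irregular $s$, keep $V_s=V_s^0$.

By \eqref{theta}, the claim and the inclusion $0\oplus\nu_sA^n\subset V_s$, this is a $\Lambda$-lattice containing $V^0$. By \eqref{theta} and Lemma \ref{irregular}, it is minimal into $1$ and $t$, and minimal from every regular $p$ with $\Psi_p=1$. In case (c) it is also minimal from $3$. Indeed, each $[3s]$ with $s$ irregular has order one, and $\nu_3\Psi_3^{-1}$ has entries in $\nn^2$.

In both cases $\nu_3\Psi_3^{-1}\equiv0$ modulo $\nn^2$. The coefficients of $x$ in \eqref{main}, for $p=3$ and then for $p=2$, give $\overline\alpha_1^{21}=\overline\alpha_2^{21}=0$. Thus \eqref{flag} holds with $Q=\overline\alpha_1^{22}$. Now apply Lemma \ref{invariance} to $\theta_{t1}$, with $U=\nn V_t$. The coefficient of $x$ in the lower right block gives $\overline\Psi_tQ=\overline\alpha_t^{22}\overline\Psi_t$. So $Q$ preserves $\ker\overline\Psi_t=0\oplus k^{n/2}$.

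(d) Take $V=V^y$. For irregular $s$, we have $\hh_s=(\nu_1,\nu_2)\subset\fa=(x,y^2)$, so Lemma \ref{irregular} applies. Together with \eqref{theta}, it shows that
\[U=\nn A^n\oplus\nn A^{n/2}\oplus\fa A^{n/2}\subset V_1\]
contains all $\theta_{1r}V_r$ with $r\ne1$. We choose $z_1=z_{12}$, so that $a_{12},a_{13}\in(x)$.

We check that $V$ is minimal from each regular $p$. The module $V_p$ is generated by $V_p^0$ and the vectors $(0,\nu_pv/y)$ with $v\in0\oplus k^{n/2}$. By Lemma \ref{irregular}, it suffices to show that $(0,\nu_sv/y)\in\nn V_s$ for irregular $s$. This vector lies in $V_s$. If it were not in $\nn V_s$, some $(\xi,\zeta)\in V_s^\dagger\subset(V^0_s)^\dagger$ would satisfy $\xi\cdot v\sim y$. Since $y\xi\in\nn\hh_sA^n$, we would get $y^2\in\nn\fa$, which is false.

So \eqref{main} holds modulo $\nn^2$ in the upper rows, and modulo $\nn\fa=(x^2,xy,y^3)$ in the lower rows. The coefficient of $x$ in $\nu_p\alpha_p^{21}-x\alpha_1^{21}$ must vanish for $p=2,3$. Under the first alternative of (d), this puts the entries of these matrices in $\nn\fa$. Under the second, it gives $\overline\alpha_1^{21}=0$ and then $\overline\alpha_2^{21}=0$, with the same conclusion.

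Now set $x=0$ in \eqref{main} and multiply by $(y\Psi)^{-1}$. We obtain
\[\partial L_p\equiv L_p\alpha_1^{11}-\Psi^{-1}\alpha_1^{22}\Psi L_p\pmod y.\]
As $L_p$ is invertible, $\Psi^{-1}\alpha_1^{22}\Psi$ has entries in $k[[y]]$. Its upper right block is divisible by $y$. This gives \eqref{flag}.
\end{proof}

\subsection{Proof of Theorem \ref{classification}}

(c)$\Rightarrow$(b) Direct substitution shows that (I), (II) and the vectors in Proposition \ref{examples}(c) are data. The discriminants of (I) and (II) are $f_1f_2f_3$ and $f_1f_2(f_1-f_2)g$. Types (III) and (IV) are covered by Proposition \ref{examples} and (T2).

(b)$\Rightarrow$(a) This is Theorem \ref{reduction}(c).

(a)$\Rightarrow$(c) Take a datum as in Theorem \ref{structure}. Multiplying the $\nu_p$ by units does not change $R$. By Lemma \ref{divisibility}(a) and Proposition \ref{obstruction}(a)(b), every admissible triple has the following property.
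\begin{itemize}
\item[$(*)$] There are at most four regular indices, all in different clusters. If there are four, then their $\nu_p$ have order one and generate $\nn$.
\end{itemize}
If $s\ne s'$ are irregular, then the cross-ratio $[1s][2s']/([2s][1s'])$ is a unit by Lemma \ref{divisibility}(b). Hence $s'$ is regular for the admissible triple $(1,2,s)$.

Assume first that some admissible triple has four regular indices $1,2,3,4$. If $m=4$, then $R$ is of type (III) by Proposition \ref{examples}(b). Otherwise, let $s$ be irregular. By Lemma \ref{divisibility}, $[sp]\sim\nu_p$ for $p\le4$, and $\nu_s=\nu_1\nu_2\nu_3\nu_4g$ with $g\in A$. In particular $\hh_s=\nn$ and $\varphi_s^{12}\sim\nu_3\nu_4g\in\nn^2$.

By $(*)$, the triple $(1,2,s)$ has no fourth regular index. So $s$ is the only irregular index, and $m=5$. The element $g$ divides all $\Delta_{sp}$, so it is a unit by Proposition \ref{obstruction}(c) for the triple $(1,2,s)$. Thus $R$ is of type (IV) by Proposition \ref{examples}(c).

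Assume now that every admissible triple has only three regular indices. Then $m\le4$. If $m=4$, write $\nu_3=[34]g$ and $\nu_4=[14][24][34]g'$ with $g,g'\in A$. We have
\[\Delta_{13}\sim\nu_1[34]g,\qquad\Delta_{14}\sim\nu_2[34]g',\qquad\Delta_{34}\sim\nu_1\nu_2gg'.\]
Here $g$ is the greatest common divisor of all $\Delta_{3p}$, and $g'$ is that of all $\Delta_{4p}$. By (D3), one of them is a unit. Exchanging $3$ and $4$ if necessary, we may assume that $g'$ is a unit.

Thus the datum has the shape (I) or (II), and $\Delta=\nu_1\nu_2\nu_3$. It remains to arrange that $\Delta$ is tame.

Suppose that $\nu_1$ and $\nu_2$ have proportional linear parts. By Proposition \ref{obstruction}(d), there are two possibilities. Either $\nu_3$ has order one and some pair of branches has contact of order at most two, or $\nu_3$ has order two and its initial form is prime to that of $\nu_1$. So $\Delta$ is tame by (T1) or (T2).

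Suppose that $(\nu_1,\nu_2)=\nn$. If $m=4$, then $[34]$ has order one and is transversal to $\nu_1$ and $\nu_2$. For both values of $m$, Proposition \ref{obstruction}(c) shows that $\nu_3$ has order at most two. Hence $\Delta$ is tame, unless $m=3$ and the initial form of $\nu_3$ is proportional to that of $\nu_1^2$ or $\nu_2^2$. In this last case, Proposition \ref{examples}(a) allows a general linear change of variables in $\nu_3$, after which (T2) applies. \qed

\subsection{Proof of Proposition \ref{examples}}\label{proof examples}

Put $\eta_p=\nu_p/[wp]$. In (a) and (b), the algebra $B$ is generated over $A$ by the entries of the $2\times m$ matrix with columns $\eta_pw$. The relations are the $2\times2$ minors and
\begin{equation}\label{det}
\eta_p[wp]=\nu_p(x,y)\qquad(1\le p\le m).
\end{equation}
Indeed, these relations hold and define the closed fibre, so they define $R$ by flatness.

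(a) Eliminating $x$ and $y$ leaves the minors and $\eta_3[w3]=g(\eta_1[w1],\eta_2[w2])$. Since $[w2]=-[w1]-[w3]$, the right-hand side is
\[g(\eta_1[w1],-\eta_2[w1])+\eta_2[w3]G\]
for a power series $G$ in the matrix entries. The column operation $\eta_3\mapsto\eta_3+G\eta_2$ removes the last term. Taking $[w1]$ and $[w3]$ as rows, and changing the sign of the second column, we get the stated matrix.

(b) Eliminating $x$ and $y$, we see that $R$ is the quotient of the completed Segre ring of $\PP^1\times\PP^3$ by two equations. Their linear parts give a map $\OO(-1)^4\to\OO^2$ on $\PP^1$. It is surjective since each $\nu_p$ has order one. Its kernel is $\OO(-a)\oplus\OO(-b)$ with $(a,b)=(2,2)$ or $(1,3)$, and the linear parts define the scroll of type $(a,b)$.

For $i\ge2$, the map $H^0(\OO(i-1)^4)\to H^0(\OO(i)^2)$ is surjective. Hence the terms of degree $i$ in the two equations can be removed by adding to the $\eta_p$ forms of bidegree $(i-1,i)$ in $(w,\eta)$. These substitutions converge to an automorphism of the completed Segre ring. So $R$ is the completed cone over the scroll.

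Now take constant vectors $c_p$ and pairwise independent linear forms $\nu_p$. By \eqref{det}, we have $a=1$ precisely when a non-zero linear map $k^2\to k^2$ sends each $c_p$ into the kernel of $\nu_p$. This is the equality of two cross-ratios, so both types occur.

(c) Let $F(w)=\prod_{p\le4}[wp]$ and $G(w)=\frac14(-F_{w_1},F_{w_0})$, so that $[wG]=F$. Let $R'$ be the invariant ring of $k[[w_0,w_1,\eta]]$ under the cyclic group of order three acting with weights $(1,1,2)$. The equation
\[(x,y)=\eta w+G(w),\]
in which the coefficients of $G$ depend on $x,y$, has a unique solution in the maximal ideal of $R'$. It defines a map $A\to R'$ under which $[w5]=F$.

Since $[wp]$ divides $[Gp]$, we have $\eta_p=[5p]/[wp]=\eta+q_p(w)$ for $p\le4$, where $q_p$ is quadratic in $w$. Thus $z_{5p}=\pm\prod_{r\ne p}\eta_r$ and all other $z_{qp}$ belong to $R'$, and we get a map $R\to R'$.

The difference $\eta_p-\eta_r$ is a unit multiple of $F/([wp][wr])$, and these differences span the quadratic forms in $w$. Therefore the entries of the vectors $\eta_pw$, together with $z_{51}$, span the classes of $\eta w_0$, $\eta w_1$, $\eta^3$ and of the cubic forms in $w$ in the cotangent space of $R'$. Hence $R\to R'$ is surjective. Both rings are domains of dimension three, so it is an isomorphism. Finally $\Delta=\nu_1\nu_2\nu_3\nu_4$, and the four factors have pairwise independent linear parts. \qed

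\end{document}
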